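\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\nabla^2}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A covariance form of the inverse logarithmic Sobolev inequality and stability in affine isoperimetry
\footnote{Keywords: inverse logarithmic Sobolev inequality, Blaschke--Santal\'o inequality, stability, optimal transport. 2020 Mathematics Subject Classification: 52A40, 39B62.}}
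\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a log-concave probability density $f=e^{-\psi}$ on $\R^n$ satisfies
$\int f\ln\det\Hess\psi\le-\ln\det\Cov(f)$, with equality only for Gaussians. Equivalently, the deficit in the inverse logarithmic Sobolev inequality is at least twice the relative entropy with respect to the nearest Gaussian. The constant $2$ is optimal in every dimension. By duality we obtain dimension-free stability of the Blaschke--Santal\'o and affine isoperimetric inequalities, without symmetry assumptions.
\end{abstract}

\section{Introduction}

Many affine inequalities for convex bodies have counterparts for log-concave functions, in which Gaussians take the place of ellipsoids. The counterpart of the affine isoperimetric inequality is the inverse logarithmic Sobolev inequality of Artstein-Avidan, Klartag, Sch\"utt and Werner \cite{AKSW}. It bounds an affine version of the Fisher information by the entropy. We show here that the entropy may be replaced by a smaller quantity which depends only on the covariance matrix.

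We first fix notation. Let $f=e^{-\psi}$ be a probability density on $\R^n$, with $\psi:\R^n\to\R\cup\{\infty\}$ convex. Its covariance matrix is $\Cov(f)$ and its entropy is $\Ent(f)=\int f\ln f\,dx$. By Alexandrov's theorem the Hessian $\Hess\psi$ exists almost everywhere on the support of $f$, and we put
$$
\cA(f)=\int_{\supp(f)} f\,\ln\det(\Hess\psi)\,dx,
$$
with $\cA(f)=-\infty$ if the negative part of the integrand is not integrable. The inequality of \cite{AKSW} reads
\begin{equation}\label{aksw}
\cA(f)\le 2\Ent(f)+n\ln(2\pi e).
\end{equation}
We denote its deficit by $\delta(f)=2\Ent(f)+n\ln(2\pi e)-\cA(f)$.

Caglar, Fradelizi, Gu\'edon, Lehec, Sch\"utt and Werner \cite{CFGLSW} derived (\ref{aksw}) from the functional Santal\'o inequality, removed the smoothness assumptions, and showed that $\delta(f)=0$ only for Gaussians. Refinements of Pinsker type are given in \cite{CKW}. Caglar and Werner \cite{CW}, building on \cite{BBF}, proved a stability estimate: on a large ball, the $L^1$-distance from $\psi$ to a quadratic function is at most $C_n\,\delta(f)^{1/(129n^2)}$. Both the constant and the exponent deteriorate with the dimension.

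Our main result is the following theorem.

\begin{theo}\label{main}
Every log-concave probability density $f=e^{-\psi}$ on $\R^n$ satisfies
\begin{equation}\label{maineq}
\int_{\supp(f)} f\,\ln\det(\Hess\psi)\,dx\ \le\ -\ln\det\Cov(f).
\end{equation}
Equality holds if and only if $f$ is Gaussian.
\end{theo}

The difference of the two sides is invariant under all invertible affine maps. It is instructive to compare (\ref{maineq}) with the inequalities of Brascamp--Lieb \cite{BL} and Cram\'er--Rao, which for smooth $\psi$ with $\Hess\psi>0$ give
$$
\Big(\int f\,(\Hess\psi)^{-1}dx\Big)^{-1}\le\Cov(f)^{-1}\le\int f\,\Hess\psi\,dx .
$$
Thus the inverse covariance lies between the harmonic and the arithmetic mean of the Hessian. Theorem \ref{main} says that, at the level of determinants, it lies above the geometric mean. One cannot go further: (\ref{maineq}) fails if the geometric mean of $\det\Hess\psi$ is replaced by a power mean of any positive order (Example \ref{gamma}).

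Let $g_f$ be the Gaussian density with the same barycenter and covariance as $f$. Among all Gaussians, it is the one with respect to which $f$ has the least relative entropy, namely
$$
D(f)=\int f\ln\frac{f}{g_f}\,dx=\Ent(f)+\frac n2\ln(2\pi e)+\frac12\ln\det\Cov(f)\ \ge 0 .
$$
Since
\begin{equation}\label{diff}
\delta(f)-2D(f)=-\cA(f)-\ln\det\Cov(f),
\end{equation}
Theorem \ref{main} contains (\ref{aksw}) together with a sharp remainder term. It also yields stability at the level of second derivatives, which we measure by
$$
\ell(\lambda)=\ln\frac{1+\lambda}{2\sqrt\lambda}\ge0 .
$$
Near $\lambda=1$ this function behaves like $(\lambda-1)^2/8$.

\begin{cor}\label{stab}
Every log-concave probability density $f=e^{-\psi}$ on $\R^n$ satisfies
\begin{equation}\label{stab1}
\delta(f)\ \ge\ 2D(f)\ \ge\ \|f-g_f\|_{L^1}^2 .
\end{equation}
The constant $2$ in the first inequality is optimal for every $n$. If $\Cov(f)=I$, then also
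\begin{equation}\label{stab2}
\delta(f)\ \ge\ \int_{\supp(f)} f\,\tr\ell(\Hess\psi)\,dx .
\end{equation}
\end{cor}

Let $\psi^*(y)=\sup_x(\langle x,y\rangle-\psi(x))$. The functional Santal\'o inequality \cite{AKM, Ball} states that $\int e^{-\psi^*}\le(2\pi)^n$ when the probability density $e^{-\psi}$ has barycenter $0$. The stability estimates for it in \cite{BBF} again have a constant and an exponent depending on $n$. From (\ref{stab2}) we deduce an estimate of optimal order which does not involve the dimension.

\begin{theo}\label{santalo}
Let $f=e^{-\psi}$ be a log-concave probability density on $\R^n$ with barycenter $0$. Then
$$
\int_{\R^n}e^{-\psi^*}dy\ \le\ (2\pi)^n\,e^{-D(f)/250}.
$$
\end{theo}

This brings us back to convex bodies. For a convex body $K\subset\R^n$ with centroid $0$, let $\Cov(K)$ be the covariance matrix of the uniform distribution on $K$, and let
$$
L_K=\frac{(\det\Cov(K))^{1/(2n)}}{\vol_n(K)^{1/n}},\qquad
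\eps(K)=\ln\frac{\vol_n(B_2^n)^2}{\vol_n(K)\vol_n(K^\circ)}
$$
be its isotropic constant and its deficit in the Blaschke--Santal\'o inequality.

\begin{cor}\label{bodies}
Let $n\ge2$ and let $K\subset\R^n$ be a convex body with centroid $0$. Let $\mathcal E$ be the centered ellipsoid of the same volume whose covariance matrix is proportional to $\Cov(K)$. Then
\begin{itemize}
\item[(i)] $\vol_n(K)\vol_n(K^\circ)\le\vol_n(B_2^n)^2\,(L_{B_2^n}/L_K)^{n/250}$;
\item[(ii)] $\vol_n(K\triangle\mathcal E)\le32\sqrt{\eps(K)}\,\vol_n(K)$;
\item[(iii)] if $n\ge4$, then $e^{-t}\mathcal E\subset K\subset e^{t}\mathcal E$ with $t=C_n\,\eps(K)^{2/(n+1)}$, where $C_n$ depends only on $n$.
\end{itemize}
\end{cor}

The affine surface area satisfies $as_1(K)^{n+1}\le n^{n+1}\vol_n(K)^n\vol_n(K^\circ)$, see \cite{Lut}. In other words,
$$
\left(\frac{as_1(K)}{as_1(B_2^n)}\right)^{n+1}\le e^{-\eps(K)}\left(\frac{\vol_n(K)}{\vol_n(B_2^n)}\right)^{n-1},
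$$
so all three estimates carry over to the affine isoperimetric inequality.

Stability of these two geometric inequalities was first studied in \cite{Bor, BaBo}. The strongest result known to us is due to B\"or\"oczky, Patsalos and Saroglou \cite{BPS}. For origin-symmetric bodies and a suitable ellipsoid, they obtain (ii) with a constant depending on $n$, and (iii) with the exponent $1/(n+1)$. The exponent $2/(n+1)$ in (iii) is optimal, as is shown by a ball with two opposite caps removed \cite{Bor}.

The proof of Theorem \ref{main} uses neither the affine isoperimetric nor the Santal\'o inequality. It starts from the twice differentiated Monge--Amp\`ere equation of optimal transport, which was studied by Kolesnikov \cite{Kol} and Klartag \cite{Kl}. Chen and Klartag \cite{ChK} combined this identity with the symmetry of the third derivatives to prove the sharp thin-shell inequality. Its use with a Gaussian source comes from the work on the slicing problem by OpenAI \cite{OAI} and by Kipp and Milman \cite{KM}. We follow the computations of \cite{KM}, whose Section 5 also suggests quadratic test functions and nonlinear normalizations of the kind used below. In \cite{ChK, KM} the term containing $\Hess\psi$ is dropped because of its sign. Here this term is the object of study, and the task is to estimate it with no loss to second order at the Gaussian. The passage from (\ref{aksw}) to the Santal\'o inequality through moment measures is taken from Fathi \cite{Fa}.

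\section{Gaussian transport for regular densities}

\begin{defn}
A probability density $e^{-\psi}$ on $\R^n$ is regular if $\psi\in C^\infty(\R^n)$ and $\alpha I\le\Hess\psi\le\beta I$ for some $0<\alpha\le\beta<\infty$.
\end{defn}

We use two facts about the Brenier map $\nabla\phi$ from a regular density $e^{-V}$ to a regular density $e^{-\psi}$. First, it is a smooth diffeomorphism of $\R^n$, see \cite{CEF}. Second, it obeys the following form of Caffarelli's contraction theorem \cite{Caf}, proved in \cite{CP}: if $A$ and $B$ are commuting positive definite matrices, then
\begin{equation}\label{caff}
\Hess V\le A^{-1}\ \text{ and }\ \Hess\psi\ge B^{-1}\qquad\Longrightarrow\qquad\Hess\phi\le A^{-1/2}B^{1/2}.
\end{equation}

Let $\gamma_n$ be the standard Gaussian measure. Functions are applied to symmetric matrices through the spectral theorem. For $\lambda>0$ put
\begin{align*}
w(\lambda)&=\frac12\int_1^\lambda\sqrt{3+s^{-2}}\,ds,\\
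F(\lambda)&=\frac32w(\lambda)^2+(\lambda-1)w(\lambda)-\frac32(\lambda^2-1)+\ln\frac{1+\lambda^2}{2}+2\ln\lambda .
\end{align*}
The goal of this section is the next proposition.

\begin{prop}\label{reg}
Let $f$ be regular. There is a positive definite matrix $P$ such that the Brenier map $\nabla\phi$ from $\gamma_n$ to the image of $f\,dx$ under $P$ satisfies
$$
\cA(f)+\ln\det\Cov(f)\ \le\ -\int_{\R^n}\tr F(\Hess\phi)\,d\gamma_n\ \le\ 0 .
$$
\end{prop}

We need three lemmas. The first gives the second inequality of the proposition.

\begin{lem}\label{scalar}
We have $F\ge0$. Moreover, for every $\eta>0$ there is $c_\eta>0$ such that $F(\lambda)\ge c_\eta(\lambda-1)^2$ whenever $|\lambda-1|\ge\eta$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{scalar}]
Write $t=\lambda-1$ and $a=\ln\lambda$. The triangle inequality for the integral of the plane vector $(\sqrt3,1/s)$ gives $4w^2\ge3t^2+a^2$. Since $2\sqrt{3+s^{-2}}\ge3+s^{-1}$, we also have $4tw\ge3t^2+ta$. Therefore
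$$
F(\lambda)\ge G(a):=\frac38(t^2+a^2)+\frac14ta-3(t-a)+\ln\cosh a .
$$
We have $G(0)=G'(0)=0$. Using $dt/da=\lambda$, we find
$$
4G''(a)=6t^2+(\lambda\ln\lambda-\lambda+1)-4\tanh^2a .
$$
The middle term is nonnegative. Moreover $\tanh a=t\,\frac{1+\lambda}{1+\lambda^2}$ and $\frac{1+\lambda}{1+\lambda^2}\le\frac{1+\sqrt2}{2}$. Hence
$$
4G''(a)\ge(3-2\sqrt2)\,t^2,
$$
and $G(a)>0$ for $a\ne0$. The last assertion follows because $G/t^2$ tends to $3/8$ as $a\to\infty$ and to $\infty$ as $a\to-\infty$.
\end{proof}

The second lemma is the integrated form of the identity used in \cite{ChK, KM, Kl, Kol}. We state it for a general source, since it will be needed again in Section \ref{dual}.

Let $e^{-V}$ be a probability density on $\R^n$, with $V$ smooth and $\Hess V$ bounded, and write $\E$ for integration against it. Let $\psi$ be smooth and convex on an open convex set $\Omega$. Let $\phi\in C^\infty(\R^n)$ be such that $\nabla\phi$ takes values in $\Omega$, the matrix $J=\Hess\phi$ is positive definite and bounded, and
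\begin{equation}\label{MA}
\psi(\nabla\phi)=V+\ln\det J .
\end{equation}
Assume that there are compactly supported Lipschitz functions $0\le\chi_R\le1$ such that, as $R\to\infty$,
\begin{equation}\label{cut}
\chi_R\to1\ \text{ pointwise},\qquad\E\langle J^{-1}\nabla\chi_R,\nabla\chi_R\rangle\to0 .
\end{equation}
At a given point, $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $J$, and $\phi_{ijk}$ are the third derivatives of $\phi$ in a corresponding orthonormal eigenbasis. We write $m[\lambda,\mu]=\frac{m(\lambda)-m(\mu)}{\lambda-\mu}$ and $m[\lambda,\lambda]=m'(\lambda)$. If $m$ is smooth near the spectrum of $J$, then in this basis (see \cite[Theorem V.3.3]{Bh})
\begin{equation}\label{DK}
(\partial_k\,m(J))_{ij}=m[\lambda_i,\lambda_j]\,\phi_{ijk}.
\end{equation}

\begin{lem}\label{transport}
Let $m:(0,\infty)\to[0,\infty)$ be nondecreasing and locally Lipschitz. Assume that $m$ is smooth, except possibly at one value which is an eigenvalue of $J$ only on a null set. Put
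$$
W=J\,\Hess\psi(\nabla\phi)\,J,\qquad
\Theta_m=\sum_{i,j,k}\left(\frac{m[\lambda_i,\lambda_j]}{\lambda_k}+\frac{m(\lambda_k)}{\lambda_i\lambda_j}\right)\phi_{ijk}^2 .
$$
Then
$$
\E\tr(m(J)W)+\E\,\Theta_m\le\E\tr(m(J)\Hess V),
$$
and both integrands on the left are nonnegative.
\end{lem}

\begin{proof}[Proof of Lemma \ref{transport}]
The nonnegativity is clear. Let
$$
\cL u=\tr(J^{-1}\Hess u)-\langle\nabla\psi(\nabla\phi),\nabla u\rangle .
$$
Differentiating (\ref{MA}) gives $J\nabla\psi(\nabla\phi)=\nabla V+\nabla\ln\det J$. The symmetry of the third derivatives gives $\operatorname{div}(J^{-1})=-J^{-1}\nabla\ln\det J$. Hence
\begin{equation}\label{div}
\cL u=e^{V}\operatorname{div}(e^{-V}J^{-1}\nabla u).
\end{equation}
Differentiating (\ref{MA}) twice, we get, with $\cL$ acting entrywise,
$$
W+Q-\cL J=\Hess V,\qquad\text{where }Q_{ij}=\tr\big(J^{-1}(\partial_iJ)J^{-1}(\partial_jJ)\big).
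$$
We multiply by the Lipschitz matrix field $\chi_R^2\,m(J)$, take the trace and integrate by parts. By (\ref{DK}) and (\ref{div}),
$$
\E\,\chi_R^2\big(\tr(m(J)W)+\Theta_m\big)=\E\,\chi_R^2\tr(m(J)\Hess V)-2\,\E\,\chi_R\langle J^{-1}\nabla\chi_R,\xi\rangle,
$$
where $\xi_k=\tr(m(J)\partial_kJ)$. By the Cauchy--Schwarz inequality and the boundedness of $J$,
$$
\langle J^{-1}\xi,\xi\rangle=\sum_k\frac1{\lambda_k}\Big(\sum_im(\lambda_i)\phi_{iik}\Big)^2
\le\tr(Jm(J))\sum_{i,k}\frac{m(\lambda_i)}{\lambda_i\lambda_k}\phi_{iik}^2\le C\,\Theta_m .
$$
So for $0<\eta<1$ the term containing $\xi$ is at most
$$
\eta\,\E\,\chi_R^2\Theta_m+C\eta^{-1}\E\langle J^{-1}\nabla\chi_R,\nabla\chi_R\rangle .
$$
We absorb the first summand on the left, let $R\to\infty$ using (\ref{cut}) and Fatou's lemma, and then let $\eta\to0$.
\end{proof}

For the rest of this section the source is $\gamma_n$ and the target is regular. Then $J$ and $J^{-1}$ are bounded, by (\ref{caff}) applied to $\nabla\phi$ and to its inverse, so the usual cutoff functions satisfy (\ref{cut}). We choose
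$$
m(\lambda)=\frac{1+\lambda^2}{2}.
$$
The coefficient of $\phi_{ijk}^2$ in $\Theta_m$ is then
$$
\frac{\lambda_i+\lambda_j}{2\lambda_k}+\frac{\lambda_k^2}{2\lambda_i\lambda_j}+\frac1{2\lambda_i\lambda_j}.
$$
Since $\phi_{ijk}$ is symmetric, the first two terms may be replaced by their averages over the permutations of $i,j,k$. By the arithmetic--geometric mean inequality these averages are at least $1$ and $1/2$. Thus
\begin{equation}\label{theta}
\Theta_m\ge\sum_{i,j,k}\left(\frac32+\frac1{2\lambda_i\lambda_j}\right)\phi_{ijk}^2\ge2\sum_k\|\partial_k\,w(J)\|_{HS}^2 .
\end{equation}
The second inequality explains the choice of $w$. It follows from (\ref{DK}) and from
$$
w[\lambda,\mu]^2\le\frac1{\lambda-\mu}\int_\mu^\lambda w'(s)^2ds=\frac34+\frac1{4\lambda\mu}.
$$

The third lemma provides a position in which $w(J)$ has mean zero.

\begin{lem}\label{position}
Let $f$ be regular. For a symmetric matrix $S$, let $\nabla\phi_S$ be the Brenier map from $\gamma_n$ to the image of $f\,dx$ under $e^S$, and let $J_S=\Hess\phi_S$. Then $\Psi(S)=\E\,w(J_S)$ vanishes for some $S$.
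\end{lem}

\begin{proof}[Proof of Lemma \ref{position}]
The potential of the target has Hessian between $\alpha e^{-2S}$ and $\beta e^{-2S}$. By (\ref{caff}), applied to $\nabla\phi_S$ and to its inverse,
\begin{equation}\label{JS}
J_S\le\alpha^{-1/2}e^S,\qquad J_S^{-1}\le\beta^{1/2}e^{-S}.
\end{equation}
The function $w$ is concave, $a\mapsto w(e^a)$ is convex, $w(1)=0$ and $w'(1)=1$. So $1-\lambda^{-1}\le\ln\lambda\le w(\lambda)\le\lambda-1$, and
\begin{equation}\label{Psi}
I-\beta^{1/2}e^{-S}\le\Psi(S)\le\alpha^{-1/2}e^S-I .
\end{equation}

We check that $\Psi$ is continuous. Let $S_j\to S$. The maps $\nabla\phi_{S_j}$ are uniformly Lipschitz and have bounded means. Any locally uniform limit of a subsequence is the gradient of a convex function and pushes $\gamma_n$ to the limiting target. By uniqueness of the Brenier map, $\nabla\phi_{S_j}\to\nabla\phi_S$ locally uniformly. By Lemma \ref{transport}, (\ref{theta}) and (\ref{JS}), the third derivatives of $\phi_{S_j}$ are bounded in $L^2(\gamma_n)$. Rellich's theorem then gives $J_{S_j}\to J_S$ in $L^2_{\rm loc}$, and in view of (\ref{JS}) we get $\Psi(S_j)\to\Psi(S)$.

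Suppose that $\Psi$ has no zero, and choose $R>0$ with $e^R>\max(\beta^{1/2},\alpha^{-1/2})$. By Brouwer's theorem, the map $S\mapsto-R\,\Psi(S)/\|\Psi(S)\|_{op}$ has a fixed point $S$ in the ball $\{\|S\|_{op}\le R\}$. Then $\Psi(S)=-\kappa S$ with $\kappa>0$, and $S$ has a unit eigenvector $v$ with eigenvalue $R$ or $-R$. By (\ref{Psi}), $\langle\Psi(S)v,v\rangle$ is positive in the first case and negative in the second. Both contradict $\Psi(S)=-\kappa S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
Take $P=e^S$, with $S$ from Lemma \ref{position}. By affine invariance we may replace $f$ by its image, so that $\E\,w(J)=0$.

The inequality $\ln\det M\le\tr M-n$, applied to $M=m(J)^{1/2}Wm(J)^{1/2}$, gives
$$
\ln\det\Hess\psi(\nabla\phi)\le\tr(m(J)W)-n-\ln\det m(J)-2\ln\det J .
$$
By Lemma \ref{transport}, (\ref{theta}) and the Gaussian Poincar\'e inequality for the entries of $w(J)$,
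$$
\E\tr(m(J)W)\le\E\tr m(J)-2\,\E\tr\big(w(J)^2\big).
$$
Hence
\begin{equation}\label{half1}
\cA(f)\le\E\tr\left[\frac{J^2-I}{2}-\ln\frac{I+J^2}{2}-2\ln J-2w(J)^2\right].
\end{equation}

We turn to the covariance. For a Lipschitz function $u$, let $a_k$ be the $L^2(\gamma_n)$-norm of its Hermite component of degree $k$. Then
$$
\Var_{\gamma_n}(u)=\sum_{k\ge1}a_k^2\le\frac12\sum_{k\ge1}ka_k^2+\frac12a_1^2=\frac12\E\|\nabla u\|^2+\frac12\|\E\nabla u\|^2 .
$$
Applying this to the coordinates of $\nabla\phi$, we get
$$
\tr\Cov(f)\le\frac12\E\|J\|_{HS}^2+\frac12\|\E J\|_{HS}^2 .
$$
Since $\E\,w(J)=0$, we have $\|\E J\|_{HS}^2\le\E\|J-w(J)\|_{HS}^2$, and we may also add the term $\E\tr w(J)$ freely. Thus
\begin{equation}\label{half2}
\ln\det\Cov(f)\le\tr\Cov(f)-n\le\E\tr\left[J^2-I-(J-I)w(J)+\frac12w(J)^2\right].
\end{equation}
The right hand sides of (\ref{half1}) and (\ref{half2}) add up to $-\E\tr F(J)$, which is nonpositive by Lemma \ref{scalar}.
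\end{proof}

\section{General $\log$-concave densities}

Before removing the regularity assumption, we record the example behind the optimality claims.

\begin{exam}\label{gamma}
Let $a>1$ and let $f=e^{-\psi}$ be the centered gamma density, that is, $f(x-a)=x^{a-1}e^{-x}/\Gamma(a)$ for $x>0$. Its variance is $a$, and $\psi''(x-a)=(a-1)/x^2$. By Stirling's formula, as $a\to\infty$ with $p>0$ fixed,
\begin{align*}
D(f)&=\frac12\ln(2\pi ea)-a-\ln\Gamma(a)+(a-1)\frac{\Gamma'(a)}{\Gamma(a)}=\frac1{3a}+O(a^{-2}),\\
\delta(f)-2D(f)&=2\frac{\Gamma'(a)}{\Gamma(a)}-\ln(a(a-1))=O(a^{-2}),\\
a\Big(\int f\,(\psi'')^p\Big)^{1/p}&=a(a-1)\Big(\frac{\Gamma(a-2p)}{\Gamma(a)}\Big)^{1/p}=1+\frac{2p}{a}+O(a^{-2}),\\
\int e^{-\psi^*}&=\frac{\Gamma(a)^2e^{2a-1}}{(a-1)^{a-1}a^a}=2\pi\exp\Big(-\frac1{3a}+O(a^{-2})\Big).
\end{align*}
\end{exam}

Thus $\delta(f)/D(f)\to2$, no power mean of positive order can be used in Theorem \ref{main}, and the linear dependence on $D(f)$ in Theorem \ref{santalo} is of the right order. Taking the product with a standard Gaussian density on $\R^{n-1}$ gives the same conclusions in $\R^n$.

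\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\cA(f)>-\infty$. Let $g_\eps$ be the centered Gaussian density with covariance $\eps I$. For $\eta,\eps>0$ put
$$
f_\eta=Z_\eta^{-1}f\,e^{-\eta\|x\|^2/2},\qquad f_{\eta,\eps}=f_\eta*g_\eps=e^{-\psi_{\eta,\eps}},
$$
where $Z_\eta$ normalizes the integral. We have $\Hess\psi_{\eta,\eps}(x)=\eps^{-1}I-\eps^{-2}C_x$, where $C_x$ is the covariance matrix of the density proportional to $y\mapsto f_\eta(y)g_\eps(x-y)$. The Brascamp--Lieb inequality gives $C_x\le(\eta+\eps^{-1})^{-1}I$. Hence
\begin{equation}\label{bounds}
\frac{\eta}{1+\eps\eta}\,I\le\Hess\psi_{\eta,\eps}\le\frac1\eps\,I,
\end{equation}
and $f_{\eta,\eps}$ is regular.

Let $x$ be an interior point of $\supp(f)$ at which $\psi$ has a second order Taylor expansion. Then $f_\eta(x+h)=q(h)+r(h)$, where $q$ is a polynomial of degree at most two and $r(h)=o(\|h\|^2)$. Since $f_\eta$ is bounded, $|r(h)|\le C\|h\|^2$ for all $h$. After the substitution $h=\sqrt\eps z$, dominated convergence shows that $r*g_\eps$ and its first two derivatives at $0$ tend to $0$ with $\eps$. Consequently
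$$
f_{\eta,\eps}(x)\to f_\eta(x),\qquad\Hess\psi_{\eta,\eps}(x)\to\Hess\psi(x)+\eta I\qquad(\eps\to0).
$$
By (\ref{bounds}), the functions $f_{\eta,\eps}\ln\det(2\eta^{-1}\Hess\psi_{\eta,\eps})$ are nonnegative for $\eps\le1/\eta$. Fatou's lemma, applied to them, gives
$$
\liminf_{\eps\to0}\cA(f_{\eta,\eps})\ge\int f_\eta\ln\det(\Hess\psi+\eta I)\,dx\ge\int f_\eta\ln\det(\Hess\psi)\,dx .
$$
As $\eta\to0$ the last integral tends to $\cA(f)$, by monotone convergence for its positive and negative parts. We can therefore choose regular densities $f_j$ which converge to $f$ in $L^1$, together with their first and second moments, such that $\liminf\cA(f_j)\ge\cA(f)$. Proposition \ref{reg} now gives (\ref{maineq}), and in particular $\cA(f)<\infty$.

Gaussians clearly give equality. Conversely, assume that $f$ gives equality. After translations, $f$ and all $f_j$ have barycenter $0$. Let $P_j$ and $\phi_j$ be given by Proposition \ref{reg} for $f_j$. Then $\int\tr F(\Hess\phi_j)\,d\gamma_n\to0$. By the Poincar\'e inequality and Lemma \ref{scalar},
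$$
\int\|\nabla\phi_j(z)-z\|^2d\gamma_n(z)\le\int\|\Hess\phi_j-I\|_{HS}^2\,d\gamma_n\to0 .
$$
So the image of $f_j\,dx$ under $P_j$ converges weakly to $\gamma_n$, and $P_j\Cov(f_j)P_j\to I$. It follows that a subsequence of $(P_j)$ converges to an invertible matrix which maps $f\,dx$ to $\gamma_n$. Thus $f$ is Gaussian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
The first inequality in (\ref{stab1}) follows from Theorem \ref{main} and (\ref{diff}), and its optimality from Example \ref{gamma}. The second is Pinsker's inequality.

For (\ref{stab2}) we may assume that $\delta(f)<\infty$. Let $g$ be the standard Gaussian density and $q=f*g$. For $y\in\R^n$ consider the probability density $f^y(x)=f(x)g(y-x)/q(y)$. Its potential has Hessian $\Hess\psi+I$. Since $\Cov(q)=2I$ and $D(q)\ge0$,
$$
\int q(y)\Ent(f^y)\,dy=\Ent(f)+\Ent(g)-\Ent(q)\le\Ent(f)+\frac n2\ln2 .
$$
We apply (\ref{aksw}) to $f^y$ and integrate against $q(y)\,dy$. This gives
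$$
\int f\ln\det\frac{\Hess\psi+I}{2}\,dx\le2\Ent(f)+n\ln(2\pi e)=\delta(f)+\cA(f).
$$
Subtracting $\frac12\cA(f)$, we get $\int f\tr\ell(\Hess\psi)\,dx\le\delta(f)+\frac12\cA(f)$. Finally, $\cA(f)\le0$ by Theorem \ref{main}.
\end{proof}

\section{Duality}\label{dual}

This section is devoted to Theorem \ref{santalo}. We assume at first that $f=e^{-\psi}$ has barycenter $0$, is supported on a bounded open convex set $\Omega$, and that $\psi$ is smooth on $\Omega$ with bounded derivatives of all orders.

Under these assumptions there is a smooth convex function $\phi$ on $\R^n$ such that $\rho=e^{-\phi}$ is a probability density and $\nabla\phi:\R^n\to\Omega$ is a diffeomorphism pushing $\rho$ forward to $f$, see \cite{BB, CEK, Kl}. One says that $f\,dx$ is the moment measure of $\phi$. The matrix $J=\Hess\phi$ is bounded \cite[Theorem 1.1]{Kl}. By the variational characterization of moment measures \cite{CEK}, the function $\phi^*$ maximizes $u\mapsto\ln\int e^{-u^*}-\int uf$ over convex functions $u$. In particular,
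\begin{equation}\label{var}
\ln\int e^{-\psi^*}dy\le\int(\psi-\phi^*)f\,dx .
\end{equation}

From now on $\E$ denotes integration against $\rho$. Equation (\ref{MA}) holds with $V=\phi$, and integrating it gives $\cA(\rho)=\Ent(\rho)-\Ent(f)$. Thus
$$
\delta(\rho)=\Ent(\rho)+\Ent(f)+n\ln(2\pi e).
$$
Integration by parts gives $\Cov(f)=\E J$ and
$$
\int\phi^*f\,dx=\E\big(\langle y,\nabla\phi\rangle-\phi\big)=n+\Ent(\rho).
$$
Together with (\ref{var}), these identities yield
\begin{align}
\ln\int e^{-\psi^*}dy&\le n\ln(2\pi)-\delta(\rho),\label{S1}\\
2D(f)&=\delta(\rho)+\ln\det(\E J)-\E\ln\det J .\label{S2}
\end{align}
It remains to bound the last difference by $\delta(\rho)$. Inequality (\ref{stab2}) controls the large eigenvalues of $J$ only logarithmically. The log-concavity of $f$ supplies the missing tail estimate.

\begin{lem}\label{tail}
Let $U=(J^{1/2}-2I)_+$. Then
$$
4\big(\E\|U\|_{HS}^2-\|\E U\|_{HS}^2\big)\le\E\tr(J-4I)_+=\E\tr(U^2+4U).
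$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{tail}]
We apply Lemma \ref{transport} with $V=\phi$. To verify (\ref{cut}), take $\chi_R=(1-(\phi-\min\phi)/R)_+$. The function $\cL\phi=n-\langle\nabla\psi(\nabla\phi),\nabla\phi\rangle$ is bounded, so by (\ref{div})
$$
\E\langle J^{-1}\nabla\chi_R,\nabla\chi_R\rangle=R^{-1}\,\E\,\chi_R\,\cL\phi\to0 .
$$

For all but countably many $b>0$, the set where $b$ is an eigenvalue of $J$ is null. For such $b$ let $m(\lambda)=(1-b/\lambda)_+$ and $u(\lambda)=(\sqrt\lambda-\sqrt b)_+$. We claim that for $\lambda,\mu\ne b$
\begin{equation}\label{two}
m[\lambda,\mu]+\frac12\left(\frac{m(\lambda)}{\mu}+\frac{m(\mu)}{\lambda}\right)\ge4\,u[\lambda,\mu]^2 .
\end{equation}
By symmetry we may assume $\mu\le\lambda$. If $\lambda<b$, both sides vanish. If $\lambda>b$ and $\mu\ge b$ (the value $\mu=b$ is allowed here), the claim reads
$$
\frac{\lambda+\mu}{2\lambda\mu}\ge\frac{4}{(\sqrt\lambda+\sqrt\mu)^2},
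$$
and $1/\sqrt{\lambda\mu}$ lies between the two sides. If $\mu<b<\lambda$, multiply (\ref{two}) by $(\lambda-\mu)^2$. The right side becomes independent of $\mu$, and the left side decreases in $\mu$. So this case follows from the case $\mu=b$.

By the symmetry of $\phi_{ijk}$, (\ref{two}) and (\ref{DK}),
$$
\Theta_m\ge4\sum_k\lambda_k^{-1}\|\partial_k\,u(J)\|_{HS}^2 .
$$
The Brascamp--Lieb inequality \cite{BL} states that $\Var_\rho(v)\le\E\langle J^{-1}\nabla v,\nabla v\rangle$. We apply it to the entries of $u(J)$, which are bounded and locally Lipschitz. With Lemma \ref{transport} we obtain
$$
4\big(\E\|u(J)\|_{HS}^2-\|\E\,u(J)\|_{HS}^2\big)\le\E\,\Theta_m\le\E\tr(m(J)J)=\E\tr(J-bI)_+ .
$$
Now let $b\to4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{santalo}]
We first work under the assumptions above. For a positive definite matrix $B$ let
$$
\Lambda(B)=\E\tr\ell(B^{-1/2}JB^{-1/2})=\E\ln\det\frac{J+B}{2}-\frac12\ln\det B-\frac12\cA(\rho).
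$$
Inequality (\ref{stab2}), applied to the image of $\rho$ under $\Cov(\rho)^{-1/2}$, says that $\Lambda(\Cov(\rho)^{-1})\le\delta(\rho)$. By Fatou's lemma, $\Lambda(B)\to\infty$ as $\|B\|_{op}+\|B^{-1}\|_{op}\to\infty$. So $\Lambda$ has a minimizer $B$, and at this point $\E(J+B)^{-1}=\frac12B^{-1}$.

We replace $f$ by its image under $B^{-1/2}$, and $\phi$ by $\phi(B^{-1/2}\,\cdot)$ plus a normalizing constant. This changes none of $D(f)$, $\delta(\rho)$ and $\int e^{-\psi^*}$. Thus we may assume that
\begin{equation}\label{pos2}
\E\tr\ell(J)\le\delta(\rho),\qquad\E\,J(I+J)^{-1}=\frac12I .
\end{equation}

Let $\Pi$ be the spectral projection of $J$ for the interval $(4,\infty)$, and let $N=\E\tr\Pi$. Since $\Pi\le\frac54J(I+J)^{-1}$, we have $\E\,\Pi\le\frac58I$. Put $\bar U=\E U$. As $U=\Pi U$, the Cauchy--Schwarz inequality gives
$$
\|\bar U\|_{HS}^4=\big(\E\tr(\bar U\Pi U)\big)^2\le\E\tr(\bar U\Pi\bar U)\;\E\|U\|_{HS}^2\le\frac58\|\bar U\|_{HS}^2\;\E\|U\|_{HS}^2 .
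$$
So $\|\bar U\|_{HS}^2\le\frac58\E\|U\|_{HS}^2$, and Lemma \ref{tail} yields $\E\tr(U^2)\le8\,\E\tr U$. On the other hand, $(\E\tr U)^2\le N\,\E\tr(U^2)$. Therefore $\E\tr U\le8N$ and $\E\tr(U^2)\le64N$, so that
\begin{equation}\label{96}
\E\tr(J-4I)_+\le96N .
\end{equation}

Let $\Phi(\lambda)=\lambda-1-\ln\lambda$. Since $\Phi'=2(1+\lambda)\ell'$ and $\Phi(1)=\ell(1)=0$, we have $\Phi\le10\,\ell$ on $(0,4]$. For $\lambda>4$ we have $\Phi(\lambda)\le(\lambda-4)+2$ and $\ell(\lambda)\ge\ln\frac54>\frac15$. By (\ref{96}) and (\ref{pos2}),
\begin{align*}
\ln\det(\E J)-\E\ln\det J\le\E\tr\Phi(J)&\le10\,\E\sum_{\lambda_i\le4}\ell(\lambda_i)+98N\\
&\le490\,\E\tr\ell(J)\le490\,\delta(\rho).
\end{align*}
Now (\ref{S2}) gives $D(f)\le250\,\delta(\rho)$, and the assertion follows from (\ref{S1}).

For a general $f$, let $f_j=e^{-\psi_j}$ be obtained from $(f*g_{1/j})\,1_{\{\|x\|<j\}}$ by normalizing and translating the barycenter to $0$. These densities satisfy our assumptions and converge to $f$ almost everywhere. Since $f$ decays exponentially, they have a common bound $Ce^{-c\|x\|}$, and hence $D(f_j)\to D(f)$. By the continuity of the Legendre transform \cite[Lemma 3.2]{AKM}, $e^{-\psi_j^*}\to e^{-\psi^*}$ in the interior of the support of $e^{-\psi^*}$. Fatou's lemma completes the proof.
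\end{proof}

\section{Convex bodies}

We now apply Theorem \ref{santalo} to the square of the gauge $\|\cdot\|_K$ of a convex body. We write $B=B_2^n$, $\eps=\eps(K)$ and $D=n\ln(L_K/L_B)$.

\begin{proof}[Proof of Corollary \ref{bodies}]
(i) Let $f=e^{-\psi}$ be the probability density proportional to $e^{-\|x\|_K^2/2}$. Integration in polar coordinates shows that $f$ has barycenter $0$, that $\Cov(f)=(n+2)\Cov(K)$, and that
$$
\Ent(f)=-\frac n2\ln(2\pi e)-\ln\frac{\vol_n(K)}{\vol_n(B)}.
$$
Hence $D(f)=D$. The Legendre transform of $\|\cdot\|_K^2/2$ is $\|\cdot\|_{K^\circ}^2/2$, so $\int e^{-\psi^*}=(2\pi)^ne^{-\eps}$. Theorem \ref{santalo} gives $D\le250\,\eps$, which is (i).

\medskip
(ii) By linear invariance we may assume that $\mathcal E=B$. Then
\begin{equation}\label{moment}
\frac1{\vol_n(B)}\int_K\|x\|^2dx=\frac n{n+2}\,e^{2D/n}.
\end{equation}
Let $\alpha=\vol_n(K\setminus B)/\vol_n(B)\le1$. We compare $K\setminus B$ and $B\setminus K$ with the spherical shells of the same volume just outside and just inside the unit sphere. This gives
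$$
\frac n{n+2}\big(e^{2D/n}-1\big)\ge\int_0^\alpha\big((1+s)^{2/n}-(1-s)^{2/n}\big)ds\ge\frac2n\alpha^2,
$$
where the last step uses the convexity of $s\mapsto s^{2/n-1}$. Thus $e^{2D/n}\ge1+x$ with $x=2(n+2)\alpha^2/n^2\le4/n$. Since
$$
\ln(1+x)\ge\frac{x}{1+x/2}\ge\frac{2\alpha^2}{n},
$$
we get $\alpha^2\le D\le250\,\eps$. As $\vol_n(K\triangle B)=2\alpha\vol_n(K)$, (ii) follows.

\medskip
(iii) We keep $\mathcal E=B$, and let $C$ denote constants depending only on $n$. In this position $n^{-1}B\subset K\subset nB$, see \cite{KLS}. In view of this and of (ii), we may assume that $\eta_0:=\eps^{1/(n+1)}\in(0,\frac14]$.

Let $r\le h$ be the radial and the support function of $K$, and let $\sigma$ be the uniform probability measure on $S^{n-1}$. Put $u=\ln r$ and $v=\ln h$. By (\ref{moment}) and the definition of $\eps$,
$$
\int r^nd\sigma=1,\qquad\int r^{n+2}d\sigma=e^{2D/n}\le1+C\eps,\qquad\int h^{-n}d\sigma=e^{-\eps}.
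$$
Since $r$ and $h$ take values in $[1/n,n]$, it follows that
\begin{align*}
\int u^2d\sigma&\le C\int\Big(r^{n+2}-1-\frac{n+2}{n}(r^n-1)\Big)d\sigma\le C\eps,\\
\int(v-u)\,d\sigma&\le C\int(r^{-n}-h^{-n})\,d\sigma\\
&=C\int(r^n+r^{-n}-2)\,d\sigma+C(1-e^{-\eps})\le C\eps .
\end{align*}
If the angle between $\theta,\theta'\in S^{n-1}$ is at most $d\le1$, then $h(\theta)\ge r(\theta')\cos d$, and so
\begin{equation}\label{uv}
u(\theta')\le v(\theta)+d^2 .
\end{equation}

For $\eta_0\le\eta\le\frac12$, let $M_\eta$ be the operator of averaging over caps of angular radius $\eta$. These operators commute, being diagonal on spherical harmonics. We have $M_\eta(v-u)\le C\eps\eta^{1-n}$. For $\theta,\theta'$ as above, the plane rotation taking $\theta$ to $\theta'$ moves every point by an angle of at most $d$. Averaging (\ref{uv}) over the pairs matched by this rotation gives
$$
M_\eta u(\theta')\le M_\eta u(\theta)+C\eps\eta^{1-n}+d^2 .
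$$
Two points at an angle of at most $2\eta$ can be joined in $k=\lceil(\eta/\eta_0)^{(n+1)/2}\rceil$ equal steps. So the values of $M_\eta u$ at such points differ by at most
$$
Ck\eps\eta^{1-n}+\frac{4\eta^2}{k}\le C\eta_0^2\Big(\frac{\eta_0}{\eta}\Big)^{(n-3)/2}.
$$
For $\eta\le\frac14$ we compare both $M_\eta u$ and $M_{2\eta}u$ with $M_{2\eta}M_\eta u=M_\eta M_{2\eta}u$, and obtain
$$
\|M_\eta u-M_{2\eta}u\|_\infty\le C\eta_0^2\Big(\frac{\eta_0}{\eta}\Big)^{(n-3)/2}.
$$
For $\frac14<\eta\le\frac12$ we have directly $\|M_\eta u\|_\infty\le C\sqrt\eps\le C\eta_0^2$. We sum over $\eta=2^j\eta_0\le\frac14$. As $n\ge4$, the geometric series converges, and $\|M_{\eta_0}u\|_\infty\le C\eta_0^2$.

Finally, we average (\ref{uv}) in each of its two variables to get
$$
u\le M_{\eta_0}v+\eta_0^2\le C\eta_0^2,\qquad v\ge M_{\eta_0}u-\eta_0^2\ge-C\eta_0^2 .
$$
This means that $e^{-C\eta_0^2}B\subset K\subset e^{C\eta_0^2}B$.
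\end{proof}

Unlike the constant in Corollary \ref{stab}, the constant $1/250$ in Theorem \ref{santalo} is not optimal. Example \ref{gamma} shows that the best constant is at most $1$. We do not know whether it equals $1$.

\begin{thebibliography}{99}

\bibitem{AKM} S. Artstein-Avidan, B. Klartag and V. Milman, \emph{The Santal\'o point of a function, and a functional form of the Santal\'o inequality}, Mathematika 51 (2004), 33--48.

\bibitem{AKSW} S. Artstein-Avidan, B. Klartag, C. Sch\"utt and E. Werner, \emph{Functional affine-isoperimetry and an inverse logarithmic Sobolev inequality}, J. Funct. Anal. 262 (2012), 4181--4204; arXiv:1110.5551.

\bibitem{Ball} K. Ball, \emph{Isometric problems in $\ell_p$ and sections of convex sets}, PhD thesis, Cambridge, 1986.

\bibitem{BaBo} K. Ball and K. J. B\"or\"oczky, \emph{Stability of some versions of the Pr\'ekopa--Leindler inequality}, Monatsh. Math. 163 (2011), 1--14.

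\bibitem{BBF} F. Barthe, K. J. B\"or\"oczky and M. Fradelizi, \emph{Stability of the functional forms of the Blaschke--Santal\'o inequality}, Monatsh. Math. 173 (2014), 135--159.

\bibitem{BB} R. Berman and B. Berndtsson, \emph{Real Monge--Amp\`ere equations and K\"ahler--Ricci solitons on toric log Fano varieties}, Ann. Fac. Sci. Toulouse Math. 22 (2013), 649--711.

\bibitem{Bh} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{Bor} K. J. B\"or\"oczky, \emph{Stability of the Blaschke--Santal\'o and the affine isoperimetric inequality}, Adv. Math. 225 (2010), 1914--1928.

\bibitem{BPS} K. J. B\"or\"oczky, K. Patsalos and C. Saroglou, \emph{On Ball's conjectured Santal\'o-type inequality}, arXiv:2602.20325.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

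\bibitem{Caf} L. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{CFGLSW} U. Caglar, M. Fradelizi, O. Gu\'edon, J. Lehec, C. Sch\"utt and E. Werner, \emph{Functional versions of $L_p$-affine surface area and entropy inequalities}, Int. Math. Res. Not. (2016), 1223--1250.

\bibitem{CKW} U. Caglar, A. Kolesnikov and E. Werner, \emph{Pinsker inequalities and related Monge--Amp\`ere equations for log-concave functions}, Indiana Univ. Math. J. 71 (2022).

\bibitem{CW} U. Caglar and E. Werner, \emph{Stability results for some geometric inequalities and their functional versions}, arXiv:1312.4148.

\bibitem{ChK} Y. Chen and B. Klartag, \emph{Digesting the proof of the sharp thin-shell inequality}, arXiv:2607.23307.

\bibitem{CP} S. Chewi and A.-A. Pooladian, \emph{An entropic generalization of Caffarelli's contraction theorem via covariance inequalities}, C. R. Math. 361 (2023); arXiv:2203.04954.

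\bibitem{CEF} D. Cordero-Erausquin and A. Figalli, \emph{Regularity of monotone transport maps between unbounded domains}, Discrete Contin. Dyn. Syst. 39 (2019), 7101--7112.

\bibitem{CEK} D. Cordero-Erausquin and B. Klartag, \emph{Moment measures}, J. Funct. Anal. 268 (2015), 3834--3866.

\bibitem{Fa} M. Fathi, \emph{A sharp symmetrized form of Talagrand's transport-entropy inequality for the Gaussian measure}, Electron. Commun. Probab. 23 (2018).

\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995), 541--559.

\bibitem{KM} C. Kipp and E. Milman, \emph{A simple proof of the Slicing Theorem via Gaussian transport}, arXiv:2611.41211.

\bibitem{Kl} B. Klartag, \emph{Logarithmically-concave moment measures I}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014, 231--260.

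\bibitem{Kol} A. Kolesnikov, \emph{Hessian metrics, $CD(K,N)$-spaces, and optimal transportation of log-concave measures}, Discrete Contin. Dyn. Syst. 34 (2014), 1511--1532.

\bibitem{Lut} E. Lutwak, \emph{Extended affine surface area}, Adv. Math. 85 (1991), 39--68.

\bibitem{OAI} OpenAI, \emph{A sharp entropy bound and the simplex inequality for isotropic constants}, preprint, October 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
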